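# Cycles with linearly many chords: a solution of the Chen–Erdős–Staton problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Erdős and Staton asked in 1996 how many edges force an $n$-vertex graph to contain a cycle with at least as many chords as vertices. The answer was conjectured to be linear in $n$, and the best known upper bound was $O(n\log^8 n)$. We disprove the conjecture and show that the answer is $\Theta\big(n\,\alpha(n)/\log\alpha(n)\big)$, where $\alpha$ is the inverse Ackermann function. The same holds for any fixed positive number of chords per vertex.

## 1. Introduction

A *chord* of a cycle is an edge that joins two of its vertices but is not an edge of the cycle. When only a bounded number of chords is required, very precise results are known. For example, Molla, Santana and Yeager [6] characterised the extremal graphs for the degree-sum condition forcing $k$ disjoint chorded cycles, and they closed by asking about cycles with more chords. The problem becomes much harder when the number of chords must be comparable to the length of the cycle.

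For $c>0$, let $f_c(n)$ be the maximum number of edges in an $n$-vertex graph in which every cycle $C$ has fewer than $c|C|$ chords. The previous results are as follows.

* Chen, Erdős and Staton [2] asked for the order of $f_1(n)$ and proved $f_1(n)=O(n^{3/2})$. The statement $f_1(n)=O(n)$ is known as the Chen–Erdős–Staton conjecture (see [3]).
* Draganić, Methuku, Munhá Correia and Sudakov [4] proved $f_1(n)=O(n\log^8n)$.
* Draganić and Girão [3] showed that large constant minimum degree forces a cycle of some length $\ell$ with $\Omega(\ell/\log^{O(1)}\ell)$ chords. They note that even obtaining $\varepsilon\ell$ chords was open.

To our knowledge, no superlinear lower bound was known for any $c$. We determine the order of $f_c(n)$ for every $c$.

Write $F^{(i)}$ for the $i$th iterate of $F$, and define
$$F_0(x)=x+1,\qquad F_{k+1}(x)=F_k^{(x+1)}(x),\qquad \alpha(n)=\min\{k\ge1: F_k(1)\ge n\}.$$

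**Theorem 1.** *For every fixed $c>0$,*
$$f_c(n)=\Theta_c\!\left(\frac{n\,\alpha(n)}{\log\alpha(n)}\right).$$

In particular, the Chen–Erdős–Staton conjecture is false, and the polylogarithmic factor in [3] cannot be replaced by a constant. Theorem 1 follows from the next two results.

**Theorem 2.** *For every integer $d\ge2$ and every $0<\varepsilon\le1$, there is a bipartite graph of average degree at least $d$ in which every cycle $C$ has fewer than $\varepsilon|C|$ chords. It has at most $F_k(1)$ vertices, where $k=O(d\log(d/\varepsilon))$.*

**Theorem 3.** *Let $K\ge2$ be an integer, and let $\alpha$ be an integer sufficiently large in terms of $K$. Every graph with maximum degree at most $F_\alpha(1)$ and average degree at least $400K\alpha/\log\alpha$ contains a cycle $C$ whose vertices span at least $K|C|$ edges.*

For the upper bound in Theorem 1, apply Theorem 3 with $K=\lceil c\rceil+1$ and $\alpha=\alpha(n)$. For the lower bound, apply Theorem 2 with $\varepsilon=\min\{c,1\}$ and $d=\lfloor c'\alpha(n)/\log\alpha(n)\rfloor$, where $c'>0$ is small. The resulting graph has fewer than $n$ vertices. Disjoint copies of it cover at least $n/2$ of the $n$ vertices, so $f_c(n)\ge nd/4$.

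**Tools and credit.** The construction starts from a variant of the random construction of Pyber, Rödl and Szemerédi [7]. It amplifies this by a recursion inspired by the augmented trees of Alon, Kostochka, Reiniger, West and Zhu [1]. The upper bound sorts vertices by degree, as in [5, 7], and uses a hierarchy of intervals in the spirit of Tarjan's analysis of set union [8]. The only substantial result that we quote is the following.

**Theorem (Janzer–Sudakov [5]).** *For every $r$ there is $C_r$ such that, for $\Delta\ge4$, every graph with maximum degree at most $\Delta$ and average degree at least $C_r\log\log\Delta$ has an $r$-regular subgraph.*

Logarithms are to base 2, and $e(S)$ is the number of edges spanned by a vertex set $S$. In auxiliary multigraphs, two parallel edges form a cycle. The function $F_k(x)$ is increasing in both variables, and for $k\ge4$ and $x\ge1$ we have the crude bounds
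$$F_k(x)\ge(10x)^{10x},\qquad F_k^{(3x)}(x)\le F_{k+1}(3x)\le F_{k+2}(x).\tag{1}$$

## 2. The construction

We raise the degree one unit at a time by gluing earlier examples along a hypergraph. The hypergraph has large degree, but the part of it that a path can use is almost a forest.

### 2.1 Templates

Fix $k\ge4$ and positive integers $N_x,\kappa_x$, for $x=1,2,\dots$, such that
$$x\kappa_x\le N_x\le F_k(x).$$
A *template* is a hypergraph on a finite nonempty set $U$, with repeated edges allowed, in which every edge $Y$ has a *type* $x$, size $N_x$ and *capacity* $\kappa(Y)=\kappa_x$. For $W\subseteq U$ put
$$\phi(W)=\sum_{Y:\,Y\cap W\ne\emptyset}\big(\min\{|Y\cap W|,\kappa(Y)\}-1\big).$$
A *$(D,\lambda)$-template* is a $D$-regular template in which all types are at least $D$ and $\phi(W)\le\lambda(|W|-1)$ for every nonempty $W$.

**Lemma 4.** *For all integers $D\ge1$ and $j\ge0$ there is a $(D,\,1+7\cdot2^{-j})$-template on at most $F_{k+2j+2}(D)$ vertices.*

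*Proof.* We use induction on $j$, for all $D$ simultaneously.

**The case $j=0$.** Define
$$x_1=D,\qquad n_i=N_{x_i},\qquad \theta_i=\frac1{24D^3n_i^2},\qquad x_{i+1}=\frac D{\theta_i}.$$
Then $D\le n_1\le n_2\le\cdots$. Let $|U|=n=n_1\cdots n_D$. By (1), $x_{i+1}\le F_k(n_i)$ and $n\le F_k(n_D)$, so $n\le F_k^{(2D)}(D)\le F_{k+2}(D)$.

For $i=1,\dots,D$, independently choose a uniformly random partition of $U$ into blocks of size $n_i$. Its blocks are edges of type $x_i$.

Given a set $W$ of size $w$, reveal the blocks containing its vertices, one vertex at a time. A *repeat* occurs when a vertex falls in a block that already contains a vertex of $W$. In the $i$th partition, the conditional probability of a repeat is always at most $wn_i/n$. If $w\le\theta_in$, the probability that some $w$-set has at least $2w$ repeats in the first $i$ partitions is therefore at most
$$\binom nw\binom{Dw}{2w}\Big(\frac{wn_i}n\Big)^{2w}\le\Big(\frac{6D^2n_i^2w}n\Big)^w\le(4D)^{-w}.$$
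The sum over $i\le D$ and $w\ge1$ is less than 1. Fix partitions for which none of these events occurs.

Let $|W|=w\ge2$. Put $\theta_0=1$, and take the largest $i\in\{0,\dots,D\}$ with $w\le\theta_in$. The first $i$ partitions contribute at most $2w$ to $\phi(W)$. Partition $i+1$, if it exists, contributes at most $w$. Because of the capacities, each partition $h\ge i+2$ contributes at most
$$\kappa_{x_h}\,\frac n{n_h}\le \frac n{x_h}=\frac{\theta_{h-1}n}D<\frac wD.$$
Thus $\phi(W)\le4w\le8(w-1)$. For $|W|=1$ we have $\phi(W)=0$.

**The induction step.** Put $\lambda=1+7\cdot2^{-j}$ and $\lambda'=(1+\lambda)/2$. We construct $i$-regular templates $X_i$, for $0\le i\le D$, satisfying
$$\phi(W)\le\lambda'|W|-\lambda\qquad\text{whenever }|W|\ge2.\tag{2}$$
Note that the right side is at least $|W|-1$. Since $\lambda\ge\lambda'$, inequality (2) gives the required bound on $\phi$ in $X_D$.

Let $X_0$ consist of $D$ isolated vertices. Suppose $X_i$ has $N\ge D$ vertices, and take an $(N,\lambda)$-template $\Gamma$. Replace every vertex $v$ of $\Gamma$ by a copy of $X_i$, and distribute the $N$ edges of $\Gamma$ at $v$ bijectively among the $N$ vertices of that copy. The result is $X_{i+1}$. Every vertex lies in exactly one new edge, and all types are at least $D$.

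Let $|W|\ge2$. Suppose $W$ meets $p$ copies of $X_i$ in exactly one vertex and $q$ copies in at least two vertices. If $q=0$, only the new edges contribute. They are disjoint, so $\phi(W)\le|W|-1$ and (2) holds.

If $q\ge1$, the old edges contribute at most $\lambda'(|W|-p)-\lambda q$. Without the $p$ single vertices, the new edges contribute at most $\lambda(q-1)$, by the property of $\Gamma$. Each single vertex adds at most 1. Hence
$$\phi(W)\le\lambda'(|W|-p)-\lambda q+\lambda(q-1)+p\le\lambda'|W|-\lambda.$$

Finally, with $k'=k+2j+2$ we have $|X_{i+1}|\le NF_{k'}(N)\le F_{k'}^{(2)}(N)$. So $|X_D|\le F_{k'+2}(D)$ by (1). ∎

### 2.2 Proof of Theorem 2

Fix $\varepsilon$. Call a bipartite graph with sides $A,B$ *$d$-good* if every vertex of $A$ has degree $d$ and
$$e(S)\le(1+\varepsilon)(|S|-1)+d(d+1)(p-1)\tag{3}$$
whenever $S$ is the vertex set of a union of $p\ge1$ disjoint paths. Single vertices count as paths.

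Put $k_0=4$ and $k_d=k_{d-1}+2\lceil\log(7d^2/\varepsilon)\rceil+4$.

**Lemma 5.** *For all integers $d\ge0$ and $x\ge1$ there is a $d$-good graph with*
$$x(2|B|+2)\le|A|\le F_{k_d}(x).$$

*Proof.* For $d=0$, take $|A|=2x$ and $B=\emptyset$.

Let $d\ge1$. By induction, choose a $(d-1)$-good graph $G_i$ for each value $i\ge1$ of the parameter. Let $N_i$ and $\kappa_i$ be its values of $|A|$ and $2|B|+2$. Put $\eta=\varepsilon/d^2$ and $D=3x$. Lemma 4 gives a $(D,1+\eta)$-template on a set $U$ with $|U|\le F_{k_d-2}(D)$.

For each edge $Y$, of type $i$ say, take a separate copy $G_Y$ of $G_i$ with sides $A_Y,B_Y$. Join $A_Y$ to $Y$ by a perfect matching. The resulting graph has sides $A=\bigcup A_Y$ and $B=U\cup\bigcup B_Y$, and every vertex of $A$ has degree $d$. By (1), $|A|=D|U|\le F_{k_d}(x)$. Also
$$2|B|+2\le2|U|+\sum_Y\kappa(Y)\le2|U|+|A|/D=|A|/x.$$

To prove (3), take $p$ disjoint paths with vertex set $S$. Leave one path intact, and delete from each of the others its endpoints that lie in $A$. This gives a union $P$ of $p'$ paths, where $1\le p'\le p$. Its vertex set $S'$ satisfies $e(S)\le e(S')+2d(p-1)$. With $m=d(d-1)$, it suffices to show
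$$e(S')\le(1+\varepsilon)(|S'|-1)+m(p'-1).\tag{4}$$

Let $W=S'\cap U$. Suppose $S'$ meets $y$ of the graphs $G_Y$, and let $p_Y\ge1$ be the number of components of $P$ inside such a graph. Sums below run over these $y$ graphs. If $W=\emptyset$, then (4) follows by adding their inequalities (3). So assume $W\neq\emptyset$.

All but at most two vertices of $S'\cap A$ have degree two in $P$. Such a vertex of $A_Y$ has a $P$-neighbour in $B_Y$, because it has only one neighbour in $U$. Consequently
$$|S'\cap A_Y|\le2|B_Y|+2=\kappa(Y).$$
The number $z$ of edges between $W$ and $S'\setminus W$ therefore satisfies
$$z\le y+\phi(W)\le y+(1+\eta)(|W|-1).$$
Deleting the at most $z$ edges of $P$ incident with $W$ leaves $|W|+\sum p_Y$ components. Hence $|W|+\sum p_Y\le p'+z$, and so
$$\sum(p_Y-1)\le p'-1+\eta(|W|-1).$$
Applying (3) in each $G_Y$, we obtain
$$\begin{aligned}e(S')&\le z+(1+\varepsilon)(|S'|-|W|-y)+m\sum(p_Y-1)\\&\le(1+\varepsilon)(|S'|-|W|)+\big(1+(m+1)\eta\big)(|W|-1)+m(p'-1).\end{aligned}$$
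Since $(m+1)\eta\le\varepsilon$, this proves (4). ∎

Take $x=1$. The graph has average degree at least $d$ and at most $2F_{k_d}(1)\le F_{k_d+1}(1)$ vertices, where $k_d=O(d\log(d/\varepsilon))$. By (3) with $p=1$, the vertices of any cycle $C$ span fewer than $(1+\varepsilon)|C|$ edges. This proves Theorem 2. ∎

## 3. Setup for the upper bound

Fix $K\ge2$, and put
$$s=2K,\qquad M=20s.$$
Call a graph *$K$-sparse* if the vertices of every cycle $C$ span fewer than $K|C|$ edges. This property passes to subgraphs, and a $K$-sparse graph contains no $K_{s,s}$.

### Intervals

We define nested partitions of the positive integers into intervals. The intervals of rank 0 are the singletons. The intervals of rank $k+1$ are formed from left to right: the one starting at $y$ is the union of $y+1$ consecutive intervals of rank $k$, called its *children*. By induction, an interval of rank $k$ starting at $y$ equals $[y,F_k(y))$.

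Let $\rho(x,y)$ be the least rank of an interval containing both $x$ and $y$. We use two facts:

* an interval containing $x$ has at most $x+1$ children;
* if $x,y<F_\alpha(1)$, then $\rho(x,y)\le\alpha$.

### Systems

Let $t\geq 2$ be real and put $L=t^M$. A *$(t,\mu)$-system* in a graph $G$ consists of:

* a nonempty family of disjoint cycles, with total vertex set $W$;
* a set $B$ of *hubs*, disjoint from $W$;
* a subgraph $H\subseteq G$ on $W\cup B$ in which $B$ is independent;
* real weights $w(v)$ for $v\in W$, with total $V$.

The graph $H$ records the edges that we count, and need not contain the edges of the cycles. We require:

**(S1)** Every $v\in W$ satisfies $\max\{M,d_H(v)\}\le w(v)\le L/t^4$ and has at most $t$ $H$-neighbours in $B$.

**(S2)** Every cycle $C$ of the family has total weight $w(C)\ge L$.

**(S3)** $|B|\le t^{18}V/L$.

**(S4)** $\sum_{v\in W}d_H(v)\ge\mu V$.

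Section 4 shows that a system forces a cycle with many chords. Section 5 constructs a system.

## 4. Merging cycles

**Proposition 6.** *There is $t_0=t_0(K)$ with the following property. If $\alpha\ge1$ and $t\ge\max\{t_0,3\alpha\}$, then a $K$-sparse graph of maximum degree at most $F_\alpha(1)$ has no $(t,1/2)$-system.*

We prove the following step under the hypotheses of the proposition.

> If there is a $(t,\mu)$-system with $1/4\le\mu\le1/2$, then there is a $(t',\mu-50/t)$-system, where $t'^M=L'=\tfrac32L$.

This suffices. The values of $t$ grow geometrically, so for large $t_0$ the total loss in $\mu$ is below $1/4$, and the step can be repeated forever. But (S1) and (S2) force every cycle of a system to have at least $t^4$ vertices, which is eventually impossible.

Throughout the step, $t$ is large in terms of $K$, and $V$ denotes the *initial* total weight. A vertex deleted from a cycle is also deleted from $W$ and $H$.

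### Ports

Represent a cycle $C$ with $w(C)\ge L$ by a circle of circumference $w(C)$, on which each vertex $v$ occupies an arc of length $w(v)$. Given $\ell\le L/t$, place $\lfloor w(C)/L\rfloor$ equally spaced windows of length $\ell$ on the circle. The vertices whose midpoints lie in one window form a *port of width $\ell$*. If the windows are rotated uniformly at random, each vertex lies in a port with probability at least $\ell/(2L)$.

To *open* a port at two distinct vertices $u,v$ in it, delete the edges and internal vertices of the $u$–$v$ path inside the port. This deletes weight at most $\ell$. Opening any nonempty set of ports of $C$ leaves disjoint paths. Each has weight at least $L-\ell$, and their endpoints are exactly the chosen vertices.

### Stage 1: inserting hubs of small degree

Call a hub *light* if its current $H$-degree is at most $L/(2t^4)$. We will move some light hubs $b$ into $W$, giving them weight $d_H(b)+\sqrt L$. This preserves (S1). The total weight always remains at most $2V+\sqrt L\,|B|\le3V$, where $B$ is the initial hub set. So there are never more than $3V/L$ ports.

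Suppose at least $V/t$ edges of $H$ meet light hubs. By (S1), we can select at least $V/t^2$ of them with distinct ends in $W$. Choose random ports of width $\sqrt L$. For some choice, the number of selected edges ending in ports is at least
$$\frac{V}{2t^2\sqrt L}>\frac{3V}L+|B|.$$
The bipartite multigraph that these edges define between ports and light hubs thus has a cycle. Open its ports at the ends of its edges, and add its hubs and edges. We again obtain disjoint cycles. Each new cycle contains a path of weight at least $L-\sqrt L$ and an inserted hub, so (S2) is preserved.

Repeat this as long as possible. One port is opened per inserted hub, so the total weight deleted is at most $t^{18}V/\sqrt L\le V/t$. Then delete the remaining light hubs, which meet fewer than $V/t$ edges. The degrees of the hubs sum to at most $V$, so from now on
$$|B|\le2t^4V/L.\tag{5}$$

### Stage 2: merging along edges between cycles

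Call a cycle *short* if its weight is less than $L'$, and *long* otherwise.

Suppose at least $V/t$ edges of $H$ join a short cycle to a different cycle. By (S1), they contain a matching of size at least $t^3V/(2L)$. Choose random ports of width $L/t$, independently on different cycles. For some choice, at least $tV/(8L)>3V/L$ matching edges have both ends in ports. The multigraph that they define on the ports has a cycle. Open its ports and add its edges.

Every added edge joins two different old cycles. So each new cycle contains at least two of the paths, and has weight at least $2(L-L/t)\ge L'$. Moreover, at least half of the opened ports lie on short cycles, and each short cycle has just one port.

Repeat this as long as possible. There were at most $3V/L$ short cycles and none is created, so the total weight deleted is at most $6V/t$. Finally, delete from $H$ the fewer than $V/t$ remaining edges that join a short cycle to a different cycle.

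**Accounting.** The sum $\sum_{v\in W}(d_H(v)-\mu w(v))$ was initially nonnegative. Deleting a vertex $v\in W$ decreases it by at most $2w(v)$, and inserting a hub decreases it by at most $\sqrt L$. The deletions at the ends of the two stages cost at most $V/t$ and $2V/t$. The sum is therefore at least $-18V/t$. The total weight is still at least $V/2$. Put
$$\nu=\mu-40/t\ge1/5,\qquad\sigma(C)=\sum_{v\in C}\big(d_H(v)-\nu w(v)\big).$$
Then $\sum_C\sigma(C)\ge2V/t$, and $\sigma(C)\le w(C)$ for every $C$.

If the long cycles contribute at least $V/t$ to this sum, keep only these cycles and $B$. Their weight is at least $V/t$, so (5) gives (S3) for $t'$. This is the required system.

Otherwise, keep only $B$ and the short cycles with $\sigma(C)\ge0$. Let $N$ be the number of these cycles. Then $N\ge V/(2tL)$, so
$$|B|\le4t^5N,\tag{6}$$
and no edge of $H$ joins two different cycles.

### Stage 3: merging through hubs

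For each remaining cycle $C$, let $Z_C$ be the set of hubs with more than $L/t^{12}$ $H$-neighbours on $C$. Then $|Z_C|\le2t^{12}$. Call the $H$-edges from $C$ to $B\setminus Z_C$ *ordinary*.

Since there is no $K_{s,s}$, at most $s|Z_C|^s$ vertices of $C$ have $s$ or more neighbours in $Z_C$. So at most $s|C|+s|Z_C|^{s+1}$ edges join $C$ to $Z_C$. By $K$-sparsity, edges inside $C$ contribute at most $s|C|$ to $\sum_{v\in C}d_H(v)$. This sum is at least $w(C)/5$, while $2s|C|\le w(C)/10$ by (S1). Hence the number of ordinary edges at $C$ is at least
$$L/10-s(2t^{12})^{s+1}\ge L/t.$$

Define the *level* $x(b)$ of a hub to be the least positive integer $x$ with $d_H(b)\le2^xL$. The level of an ordinary edge is that of its hub. All levels are below $F_\alpha(1)$, and (6) gives
$$\sum_b2^{x(b)}\le2|B|+\frac2L\sum_bd_H(b)\le t^6N.\tag{7}$$
Let $\mathcal T(x)$ be the set of largest elements of the children of the intervals of ranks $1,\dots,\alpha$ containing $x$. Then $x\in\mathcal T(x)$ and $|\mathcal T(x)|\le\alpha(x+1)\le\alpha2^x$.

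**Claim.** *Every cycle $C$ has an integer threshold $\tau(C)\geq 1$ and a set $E_C$ of $g=\lceil L/t^2\rceil$ ordinary edges such that:*

1. *every level $x$ occurring in $E_C$ satisfies $x\le\tau(C)$ and $\tau(C)\in\mathcal T(x)$;*
2. *at most $L/t$ ordinary edges at $C$ have level below $\tau(C)$.*

*Proof.* List the ordinary edges by increasing level. For $0\le j\le\alpha+2$, let $x_j$ be the level of edge number $jg+1$. These edges exist because $(\alpha+2)g+1\le L/t$.

The $\alpha+2$ numbers $k_j=\rho(x_j,x_{j+1})$ lie in $\{0,\dots,\alpha\}$, so $k_{j+1}\ge k_j$ for some $j$. If $k_j=0$, put $\tau(C)=x_j$. Otherwise, let $\tau(C)$ be the largest element of the interval of rank $k_j-1$ containing $x_{j+1}$. In both cases $x_{j+1}\le\tau(C)\le x_{j+2}$, and $\tau(C)\in\mathcal T(x)$ for all $x\in[x_j,x_{j+1}]$. Let $E_C$ consist of the edges numbered $jg+1,\dots,(j+1)g$. ∎

Choose $R\subseteq B$ by including each hub independently with probability $t^{-8}$. Call $C$ *usable* if at least $L/(2t^{10})$ edges of $E_C$ end in $R$, and at most $L/t$ edges of $H$ join $C$ to $R$.

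Each hub meets at most $L/t^{12}$ edges of $E_C$. So by Chebyshev's inequality the first condition fails with probability at most $4/t^2$. By Markov's inequality the second fails with probability at most $2/t^7$. Thus $C$ is usable with probability at least $1/2$.

For each $\tau\ge1$, let $N_\tau$ be the number of usable cycles with threshold $\tau$, and put
$$R_\tau=\{b\in R: x(b)\le\tau,\ \tau\in\mathcal T(x(b))\},\qquad B_\tau=\{b\in B:x(b)\ge\tau\}.$$
Using (7), we get
$$\mathbb E\sum_\tau N_\tau\ge N/2,\qquad\mathbb E\sum_\tau|R_\tau|\le N/t,\qquad\sum_\tau2^\tau|B_\tau|\le2t^6N.$$
We can therefore fix $R$ and $\tau$ with
$$N_\tau>2|R_\tau|+2^\tau|B_\tau|/t^7.\tag{8}$$

We now merge some of these $N_\tau$ cycles using hubs from $R_\tau$. Call an unused one *free* if at least $L/(4t^{10})$ edges of $E_C$ end at unused hubs of $R_\tau$. These edges form a bipartite graph of maximum degree at most $L/t^{12}$, so they contain a matching of size at least $t^2/4\ge2t$. Since $w(C)<2L$, two of the matching edges end in a common port of width $L/t$, suitably placed. Represent $C$ by an auxiliary edge between their two hubs.

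If there are more than $|R_\tau|$ free cycles, the auxiliary edges contain a cycle. Open the corresponding ports and join the resulting paths through the corresponding hubs. This gives one cycle of weight at least $2(L-L/t)\ge L'$. Mark these cycles and hubs as used, and repeat as long as possible.

Suppose $h$ cycles, and hence $h$ hubs, are used in total. The used hubs meet at most $h2^\tau L$ edges. So at most $4t^{10}2^\tau h$ unused cycles fail to be free, and
$$N_\tau\le h+4t^{10}2^\tau h+|R_\tau|.$$
With (8), this gives $N_\tau\le10t^{10}2^\tau h$. Hence $h\ge1$ and $|B_\tau|\le10t^{17}h$.

Keep only the newly formed cycles, and take as hub set
$$B'=\Big(B_\tau\cup\bigcup_{C\text{ used}}Z_C\Big)\setminus R.$$
Give the used hubs weight $M$ and no $H$-edges, and restrict $H$ to the retained vertices. Conditions (S1) and (S2) hold for $t'$. The new total weight $V'$ is at least $hL/2$, and
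$$|B'|\le11t^{17}h\le t'^{18}V'/L',$$
which is (S3).

Each used cycle had $\sigma(C)\ge0$. It loses at most $L/t$ ordinary edges of level below $\tau$, at most $L/t$ edges to $R$, and vertices of total weight at most $L/t$. It also accounts for one new vertex of weight $M\le L/t$. So the sum of $\sigma$ over the new cycles is at least $-5hL/t\ge-10V'/t$. This is (S4) with $\mu-50/t$, and Proposition 6 is proved. ∎

**Corollary 7.** *For $\Delta\ge4$, a $K$-sparse graph of maximum degree at most $\Delta$ has average degree $O_K(\log\log\Delta)$.*

*Proof.* By the Janzer–Sudakov theorem, it suffices to find one $r$ such that no $r$-regular graph is $K$-sparse. Take $r=L=t^M$, where $t$ is a large multiple of 4. Then $t\ge3\alpha(r)$.

In an $r$-regular graph on $n$ vertices, include each vertex in $B$ independently with probability $t/(2r)$. Call a vertex *typical* if it lies outside $B$ and has between $t/4$ and $t$ neighbours in $B$. By the inequalities of Chebyshev and Markov, some outcome has $|B|\le tn/r$ and at least $0.9n$ typical vertices.

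Any set of at least $0.6n$ vertices induces average degree at least $r/3$, and so contains a cycle of length at least $r/6$. We can therefore greedily find disjoint such cycles that consist of typical vertices and cover at least $0.3n$ vertices. Give each covered vertex weight $t/4$, and put $t/4$ of its edges to $B$ into $H$. This is a $(t,1/2)$-system, so the graph is not $K$-sparse by Proposition 6. ∎

## 5. Constructing a system: proof of Theorem 3

Suppose a $K$-sparse graph satisfies the hypotheses of Theorem 3. Let $d$ be the least multiple of $8s$ that is at least $40s\alpha/\log\alpha$, and put
$$m=\lceil16s\alpha/d\rceil,\qquad t=d^2,\qquad L=t^M,\qquad Q=2^{L^4}.$$
Since $m\le0.4\log\alpha+1$ and $\alpha$ is large, we have
$$2^{m+1}\le\sqrt d,\qquad t\ge\max\{t_0,3\alpha\}.$$
We will construct a $(t,1/2)$-system, contradicting Proposition 6.

The average degree is at least $4d$, so there is a bipartite subgraph of minimum degree at least $d$. Let $A$ be its larger side. Keep exactly $d$ edges at each vertex of $A$, and discard isolated vertices. From now on we work in this graph, with sides $A,B$, where $|B|\le|A|=N$.

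In this section, the *level* $x(b)$ of $b\in B$ is the least positive integer $x$ with $\deg b\le Q^x$. All levels are below $F_\alpha(1)$. Since $Q^{x(b)}\le Q\deg b$, and $x+1\le Q^{x-3}$ for $x\ge4$, we have
$$\sum_bQ^{x(b)}\le QdN,\qquad\sum_{b:\,x(b)\ge4}(x(b)+1)\le N/Q.\tag{9}$$
Fix a linear order of $B$ along which the levels are nondecreasing.

### Step 1: neighbourhoods are spread over many levels

*At least half of the vertices of $A$ have fewer than $d/20$ neighbours on each level.*

Let $B_x$ be the set of vertices of level $x$, and let $A_x$ be the set of vertices with at least $d/20$ neighbours in $B_x$. If the statement fails, then $\sum_x|A_x|>N/2$. By (9) and $|B|\le N$, some $x$ satisfies
$$|A_x|>\frac{|B_x|}4+\frac{Q^{x-1}|B_x|}{4d}.$$
Choose $\lceil|B_x|/8\rceil$ vertices of $A_x$ one at a time, never choosing a neighbour of a vertex of $B_x$ that already has $Q^2$ chosen neighbours. This is possible, because before each choice the number of unavailable vertices is at most
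$$\frac{|B_x|}8+\frac{d|B_x|}{8Q^2}\,Q^x<|A_x|.$$
The chosen vertices and $B_x$ induce a graph of maximum degree at most $Q^2$ and average degree at least $d/90$. As $\log\log Q^2=O_K(\log d)$, this contradicts Corollary 7.

### Step 2: pivots and thresholds

Let $a$ have fewer than $d/20$ neighbours on each level. For $0\le j\le d/(8s)$, let $c_j$ be its neighbour number $d/4+2sj$ in the order of $B$. Then $x(c_0)\ge4$.

The numbers $k_j=\rho(x(c_j),x(c_{j+1}))$ lie in $\{0,\dots,\alpha\}$, and $m(d/(8s)-1)>\alpha$. So $k_{j+1}>k_j-m$ for some $j$. Fix such a $j$. Call $c(a)=c_{j+1}$ the *pivot* of $a$, and call the $s+1$ neighbours of $a$ just before the pivot its *low neighbours*.

By pigeonhole, there is a set $A_0$ of at least $N/d^2$ such vertices for which the selected $k_j$ has a common value $k$. Put $k^*=\max\{k-m,0\}$. For $a\in A_0$, let $J_i(a)$ be the interval of rank $i$ containing $x(c(a))$, and define the *threshold*
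$$\tau(a)=\max J_{k^*}(a).$$
Then:

**(P1)** The levels of the low neighbours of $a$ are at least 4 and lie in $J_k(a)$.

**(P2)** At least $d/4$ neighbours of $a$ have level at least $\tau(a)+4$.

The first property is immediate. For the second, note that $\tau(a)\le x(c_{j+2})$. This is clear if $k^*=0$, and otherwise follows from $k_{j+1}>k^*$. So the last $d/2$ neighbours of $a$ have level at least $\tau(a)$, and fewer than $4d/20$ of them have level below $\tau(a)+4$.

### Step 3: shallow trees with few distinct leaves

**Lemma 8.** *There are a set $A_1\subseteq A_0$, sets $Z_\tau\subseteq B$, and trees $T_a\ni a$ for $a\in A_1$, such that*
$$|A_1|\ge N/Q,\qquad\sum_\tau|Z_\tau|\le|A_1|/L^s,$$
*and the following hold.*

**(T1)** *The leaves of $T_a$ are exactly its vertices in $Z_{\tau(a)}$. Two trees with the same threshold can share only leaves.*

**(T2)** *All vertices of $T_a$ are within distance $\sqrt d$ of $a$ in $T_a$, and those in $B$ have level at most $\tau(a)$.*

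**(T3)** *Either $T_a$ is a star with centre $a$ and $s$ leaves, or $T_a-a$ has two components, each containing $L$ leaves of $T_a$.*

*Proof.* Call a pair $(b,\tau)$ *popular* if $b$ is a low neighbour of at least $L^{s+1}$ vertices of $A_0$ with threshold $\tau$. There are at most $(s+1)|A_0|/L^{s+1}$ popular pairs.

Suppose at least half of the vertices $a\in A_0$ have $s$ low neighbours $b$ for which $(b,\tau(a))$ is popular. Then take these vertices as $A_1$, take the corresponding stars as the trees, and let $Z_\tau=\{b:(b,\tau)\text{ is popular}\}$.

Otherwise, at least half have two low neighbours $u(a),v(a)$ giving unpopular pairs. Greedily select a set $\mathcal F$ of at least $|A_0|/(4L^{s+1})$ of them such that the sets $\{u(a),v(a)\}$ are disjoint for members with the same threshold.

Start with the paths $T_a=u(a)\,a\,v(a)$. In $2L$ rounds we attach $L$ paths, called *arms*, at each of $u(a)$ and $v(a)$, discarding members of $\mathcal F$ as we go. We maintain two properties:

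* trees of different members share no vertex of $A$;
* all vertices of $T_a\cap B$ precede $c(a)$.

Each arm will have length at most $2^{m+1}-2$, so each tree will have at most $r:=Ld$ vertices. We will check below that throughout
$$|\mathcal F|\ge2^{-L^3}N>4N/\sqrt Q.\tag{10}$$

**Adding one arm.** We describe a round that adds an arm at $u(a)$; the rounds for $v(a)$ are identical.

Colour all vertices red or blue, independently and uniformly. Keep a member $a$ if $a,u(a),c(a)$ are red and all other vertices of $T_a$ are blue. Fix a colouring that keeps at least a $2^{-r-1}$ fraction of the members.

For each member we grow a red path $P_a$ from $u(a)$ to a *tip* $z(a)\in B$, starting with the one-vertex path $u(a)$. After $j$ steps, where $j\le k-k^*\le m$, the following will hold.

* The path $P_a$ has length at most $2^{j+1}-2$ and avoids $a$. Its vertices in $B$ precede $c(a)$.
* The level of $z(a)$ is at least 4 and lies in $J_{k-j}(a)$. If $j\ge1$, then $z(a)$ comes after $u(a)$.
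* The graphs $T_a\cup P_a$ of different members share no vertex of $A$.

For $j=0$ these follow from (P1) and the two maintained properties.

Call a pair $(z,\tau)$ *crowded* if it equals $(z(a),\tau(a))$ for at least $\sqrt Q$ current members. There are at most $N/\sqrt Q$ crowded pairs, and there are none when $j=0$. If at least half of the members have crowded pairs, keep just those members, add $P_a$ to $T_a$, and end the round. The colouring ensures that $P_a$ meets $T_a$ only in $u(a)$.

Otherwise, discard the members with crowded pairs. We must have $j<k-k^*$. Indeed, if $j=k-k^*$, then $z(a)$ determines $\tau(a)$. By (9), at most $\sqrt Q\cdot N/Q$ members would remain, contrary to (10).

Group the remaining members according to $(z(a),J_{k-j-1}(a))$. The interval here is a child of the interval of rank $k-j$ containing $x(z(a))$. So by (9) there are at most $N/Q$ groups. In each group, repeatedly pair off two members with different thresholds. Fewer than $\sqrt Q$ members are left in each group, and we discard them.

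For each pair $a',a$, labelled so that $\tau(a')<\tau(a)$, discard $a'$. Replace $P_a$ by a path from $u(a)$ to $c(a')$ in the connected red graph
$$P_a\ \cup\ P_{a'}\ \cup\ u(a')\,a'\,c(a').$$
Its length is at most $2(2^{j+1}-2)+2=2^{j+2}-2$. The new tip $c(a')$ comes after the common old tip. It precedes $c(a)$, because $\tau(a')<\tau(a)$. Its level lies in $J_{k-j-1}(a')=J_{k-j-1}(a)$. Any new vertices of $A$ on the path belonged to the discarded member $a'$. So all three properties hold for $j+1$.

By (10), each step keeps at least $1/8$ of the members. A round has at most $m$ steps, so it keeps at least a $2^{-(r+3m+2)}$ fraction. Over all $2L$ rounds, including the initial selection, we keep at least $2^{-O(L^2d)}N$ members. This justifies (10) inductively.

The trees now satisfy (T2) and (T3). The number of distinct pairs $(z,\tau(a))$, with $z$ a leaf of $T_a$, is at most $2LN/\sqrt Q$.

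**Making the trees internally disjoint.** Use one more random colouring, keeping $a$ if $u(a),v(a)$ are red and the rest of $T_a$ is blue. Some colouring keeps at least a $2^{-r}$ fraction, so (10) still holds. Now $u(a)$ and $v(a)$ lie in no other tree with threshold $\tau(a)$.

Define the *multiplicity* of a vertex of $T_a$ to be the number of trees with threshold $\tau(a)$ that contain it. Put $\Lambda=L^{s+7}$. For every $a\in\mathcal F$ there is $i\in\{0,\dots,r\}$ such that no vertex of $T_a$ has multiplicity in $(\Lambda^i,\Lambda^{i+1}]$. Fix an $i$ that works for at least $|\mathcal F|/(r+1)$ members.

Let $Z_\tau$ consist of all leaves of trees with threshold $\tau$, together with all vertices that lie in more than $\Lambda^{i+1}$ such trees. Then $Z_\tau\subseteq B$, and $u(a),v(a)\notin Z_{\tau(a)}$.

For the members for which $i$ works, cut each arm at its first vertex in $Z_{\tau(a)}$. This preserves (T2) and (T3). Every non-leaf vertex of these trees has multiplicity at most $\Lambda^i$. So we can greedily select a set $A_1$ satisfying (T1), with
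$$|A_1|\ge\frac{|\mathcal F|}{(r+1)r\Lambda^i}\ge2^{-2L^3}N\ge N/Q.$$
Finally, since $r\le L^2$,
$$\sum_\tau|Z_\tau|\le\frac{r|\mathcal F|}{\Lambda^{i+1}}+\frac{2LN}{\sqrt Q}\le\frac{2r^3}\Lambda|A_1|+\frac{2LN}{\sqrt Q}\le\frac{|A_1|}{L^s}.\qquad∎$$

### Step 4: from trees to cycles

Let $N_\tau$ be the number of members of $A_1$ with threshold $\tau$, and let $B^\tau=\{b:x(b)\ge\tau+4\}$. By (9),
$$\sum_\tau Q^{\tau+1}|B^\tau|\le2\sum_bQ^{x(b)-3}\le2dN/Q^2<|A_1|/2.$$
Together with Lemma 8, this gives a $\tau$ with
$$N_\tau>\tfrac12L^s|Z_\tau|+Q^{\tau+1}|B^\tau|.\tag{11}$$

Consider only trees with this threshold. A *link* of $T_a$ is a path in $T_a$ that joins two leaves and passes through $a$. A *ring* is a cycle formed from links of at least $L$ distinct trees, one link from each.

**Claim.** *A collection of trees from which no ring can be formed has at most $N_\tau/2$ members.*

*Proof.* Build a simple graph $\Gamma$ on $Z_\tau$ by going through the trees in turn. If the current tree has a link whose ends are not yet adjacent, join the ends of one such link.

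By (T1), a cycle of length at least $L$ in $\Gamma$ would give a ring. Hence $\Gamma$ is $L$-degenerate and contains no $K_{L,L}$. In particular, it has at most $L|Z_\tau|$ edges and at most $L^{s-1}|Z_\tau|$ copies of $K_s$.

If a tree contributed no edge, then the ends of each of its links are adjacent in $\Gamma$. By (T3) and the absence of $K_{L,L}$, the tree is a star whose leaves form a $K_s$. Fewer than $s$ stars have the same leaf set, since our graph has no $K_{s,s}$. So the collection has at most $(L+sL^{s-1})|Z_\tau|$ members, which is at most $N_\tau/2$ by (11). ∎

Take a maximal family of vertex-disjoint rings. Suppose it uses $h$ trees, and hence $h$ vertices of $Z_\tau$. By (T1) the trees are edge-disjoint, and by (T2) each used vertex of $Z_\tau$ has degree at most $Q^\tau$. So at most $hQ^\tau$ trees contain a used vertex of $Z_\tau$. All other trees are disjoint from the rings. By maximality and the claim,
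$$N_\tau\le hQ^\tau+N_\tau/2.$$
With (11), this gives $h\ge1$ and $|B^\tau|\le2h/Q$.

Take the rings as the cycles of a system, and $B^\tau$ as its hub set. By (T2), the hubs lie outside the rings. For each of the $h$ used trees $T_a$, give $a$ weight $d/4$, and put into $H$ exactly $d/4$ edges from $a$ to $B^\tau$. This is possible by (P2). Give every other vertex of the rings weight $M$.

The rings have at most $2h\sqrt d$ vertices in total. So their total weight $V$ satisfies
$$hd/4\le V\le hd/4+2Mh\sqrt d\le hd/2.$$
This gives (S4) with $\mu=1/2$. Conditions (S1) and (S2) are immediate, and (S3) holds because $|B^\tau|\le2h/Q\le V/L$.

We have constructed a $(t,1/2)$-system, contradicting Proposition 6. This proves Theorem 3, and with it Theorem 1. ∎
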